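# The Morse inequalities for area by convex interpolation in small balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a direct proof of the Marques–Montezuma–Neves strong Morse inequalities for the area functional on a closed manifold. The proof uses neither Almgren–Pitts theory nor any multiplicity one or min-max index theorem. It needs only basic BV theory, the regularity of perimeter minimizers, and the compactness theorems of Schoen–Simon and Sharp.

## 1. Introduction

Let $(M^{n+1},g)$ be closed and connected, with $3\le n+1\le7$. Assume that $g$ is *bumpy*: no closed immersed minimal hypersurface has a nonzero Jacobi field.

Let $\mathcal Z$ be the space of mod 2 flat $n$-cycles that bound, with the $\mathbf F$-topology (flat plus varifold convergence). Put $\mathcal Z^a=\{\mathbf M<a\}$ and $b_q(a)=\dim H_q(\mathcal Z^a;\mathbb Z_2)$. Let $c_q(a)$ count the smooth embedded minimal hypersurfaces of index $q$ in $\mathcal Z^a$. They may be disconnected or empty.

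**Theorem** ([MMN, Theorem 1.1]). *For all $a>0$ and $p\ge0$ we have $b_p(a)<\infty$ and*
$$\sum_{q=0}^p(-1)^{p-q}c_q(a)\ \ge\ \sum_{q=0}^p(-1)^{p-q}b_q(a).$$
*In particular $c_p(a)\ge b_p(a)$.*

**Previous work.** The only proof I know is that of [MMN]. It rests on:

- Almgren–Pitts theory [P];
- the index bounds and interpolation theory of Marques–Neves [MN1, MN2];
- Zhou's multiplicity one theorem [Z], and hence min-max theory for prescribed mean curvature [ZZ].

Several of those proofs have to be adapted to relative classes, and the metric is perturbed to make areas rationally independent. Multiplicity one and index theorems are also known for the Allen–Cahn equation, by Chodosh–Mantoulidis [CM] in dimension three and recently by Liu, Luo, Wang, Wei, Wei and Wu [L+] up to dimension seven. They require a delicate analysis of phase transitions.

**What is new.** We prove the theorem in full without any of these results and without changing the metric. The separate theorem of [MMN] on hypersurfaces with boundary is not treated here.

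We regard a set as a function with values $\pm1$, and allow values in $[-1,1]$ on boundedly many disjoint pieces of diameter less than $r$. Total variation is convex, so any better competitor in a small ball can be reached along a straight line, with no barrier. A rounding step keeps the number of pieces bounded.

Min-max in this class therefore produces a boundary that is *exactly* minimizing at scale $r$ away from a few small balls. Regularity needs no replacements. The sheets are at least a constant times $r$ apart, while the first variation is $O(r^2)$, and comparing these two facts gives multiplicity one.

**Borrowed ideas.** Pull-tight and deformations in disjoint regions come from [P]. Relaxation and thresholding are familiar from image processing [CEN], and localized families from Guth–Liokumovich [GL]. Shifted grids are due to Kolmogorov and Ostrand. Interpolation by unions and intersections appears in [ChL, D]. The general position argument for the index and the squeezing onto a strictly stable hypersurface are modelled on [MN1]. Lemma 7 is a form of White's local min-max theorem [W, MN2], proved by the selection method of [CiL, AFM]. We prove the versions we need.

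## 2. Notation and classical facts

Fix $a>0$ and an integer $k\ge1$. Homology has coefficients in $\mathbb Z_2$.

Let $\mathcal U$ be the set of BV functions $u:M\to[-1,1]$, and put
$$A(u;E)=\tfrac12|Du|(E),\qquad A(u)=A(u;M),\qquad m(u)=\int_M(1-|u|).$$
We give $\mathcal U$ the *strict topology*: convergence in $L^1$ together with convergence of $A$.

Call $u$ *sharp* on $E$ if $|u|=1$ a.e. on $E$. The functions sharp on $M$ form the space $\mathcal C$ of sets of finite perimeter, and $\mathcal C^t=\mathcal C\cap\{A<t\}$. Let $V_u$ be the varifold with weight $\frac12|Du|$ and planes $\nu_u^\perp$, where $\nu_u=Du/|Du|$. For a diffeomorphism $F$ write $Fu=u\circ F^{-1}$, so that $V_{Fu}=F_\#V_u$.

We use the following classical results.

**(F1) BV theory** [AFP]. We use compactness, lower semicontinuity, the coarea formula, traces, strict approximation by smooth functions and smooth sets, and the inequality $A(u\vee w)+A(u\wedge w)\le A(u)+A(w)$. We also use Reshetnyak's theorem: if $u_j\to u$ in $L^1$ and $|Du_j|\rightharpoonup|Du|$ in an open set, then $\int\varphi(y,\nu_{u_j})\,d|Du_j|\to\int\varphi(y,\nu_u)\,d|Du|$ for continuous $\varphi$ compactly supported over that set.

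**(F2) Regularity** (De Giorgi, Federer, Simons, Almgren; see [Ma, Part III]). In our dimensions, a locally perimeter minimizing set has smooth embedded boundary. Also, suppose that $w_j\in\mathcal C$ satisfy $A(w_j)\le A(w)+C\|w-w_j\|_1$ for all $w\in\mathcal C$ and converge in $L^1$ to a smooth set. Then their boundaries are eventually normal graphs over its boundary, tending to zero in $C^1$.

**(F3) Schoen–Simon** [SS]. In a small ball, embedded stable minimal hypersurfaces of bounded area subconverge locally smoothly, with finitely many sheets, to an embedded one. If the support of a stationary integral varifold is smooth, embedded and stable in a punctured ball, then it is smooth across the puncture. (For $n=2$ see also [Sh, Remark 2.2].)

**(F4) Sharp** [Sh]. A bumpy metric has only finitely many closed embedded minimal hypersurfaces with given bounds on area and index.

By (F1) and the constancy theorem, $u\mapsto\partial\{u=1\}$ is a double covering $\mathcal C\to\mathcal Z$. Its deck transformation is $u\mapsto-u$, and it carries $A$ to $\mathbf M$.

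A *critical set* is a $u\in\mathcal C$ whose boundary is a smooth embedded minimal hypersurface of index at most $k$. Its area is a *critical value*.

Let $\mathcal P$ be the closure of $\{(u,V_u):u\in\mathcal U,\ A(u)\le a+1\}$ under $L^1$ and varifold convergence. It is compact and metrizable, and we identify $u$ with $(u,V_u)$. By (F1), each pair $(u,V)\in\mathcal P$ satisfies $A(Fu)\le\mathbf M(F_\#V)$ and $\frac12|Du|\le\|V\|$. Moreover $V=V_u$ on any open set where these two measures agree.

Given vector fields $X_1,\dots,X_i$, let $F_v$ be the time-one flow of $\sum v_lX_l$. Let $G(V)\in\mathbb R^i$ be the gradient at $0$ of $v\mapsto\mathbf M(F_{v\#}V)$. Suppose the Hessian at $0$ is negative definite for $V=V_0$. After multiplying the fields by a small constant, Taylor's theorem gives $\kappa>0$ with
$$\mathbf M(F_{v\#}V)\le\mathbf M(V)+G(V)\cdot v-\kappa|v|^2\qquad(|v|\le1,\ V\text{ near }V_0).\tag{1}$$

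## 3. From functions back to sets

This section shows that no homology is lost by allowing functions with small $m(u)$.

**Lemma 1.** *Let $\mathcal K\subset\mathcal U$ be compact and let $f$ be a Morse function. For a dense set of $\psi\in\mathrm{Diff}^1(M)$, every set $\psi(f^{-1}(t))$ is $|Du|$-null for every $u\in\mathcal K$.*

*Proof.* Points are null. Cover the regular points of $f$ by countably many compact boxes $R$, each in a chart with $y_{n+1}=f$. By Baire's theorem it suffices to show that, for each $R$ and $\varepsilon>0$, the condition
$$|Du|\big(\psi(R\cap f^{-1}(t))\big)<\varepsilon\quad\text{for all }u\in\mathcal K,\ t\in\mathbb R$$
is open and dense. It is open by compactness and upper semicontinuity.

For density, replace $\mathcal K$ by $\psi^{-1}\mathcal K$, so that we need only perturb the identity. Put $\psi_j(y)=y+\tau j^{-1}\sin(jy_1)e_{n+1}$ on $R$, and cut this off outside $R$. Then $\psi_j$ is $O(\tau)$-close to the identity in $C^1$.

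Suppose that $|Du_j|(\Gamma_j)\ge\varepsilon$ along a subsequence, where $\Gamma_j=\psi_j(R\cap f^{-1}(t_j))$, $t_j\to t$, and $u_j\to u$ in $\mathcal K$. Given $\theta>0$, Reshetnyak's theorem provides a continuous field $\xi$ with $\int|\nu_{u_j}-\xi|\,d|Du_j|<\theta^2$ for large $j$. On $\Gamma_j$ we have $|Du_j|\le2\mathcal H^n$, and $\nu_{u_j}$ is normal to $\Gamma_j$.

Divide the base of the graph $\Gamma_j$ into small cubes, independent of $j$, over which $\xi$ oscillates by less than $\theta$. Over each cube, the condition that a normal is within $\theta$ of $\xi$ confines $\cos(jy_1)$ to an interval of length $C\theta/\tau$. Hence
$$\limsup_j|Du_j|(\Gamma_j)\le\theta+C\sqrt{\theta/\tau}.$$
For small $\theta$ this is a contradiction. ∎

For $E=\psi(\{f<t\})$ and $\Gamma=\psi(f^{-1}(t))$, let $[u,w]_E$ equal $w$ on $E$ and $u$ elsewhere. Suppose that $u$ and $w$ are sharp near $\Gamma$, and that $\Gamma$ is null for $|Du|$ and $|Dw|$. At almost every point of $\Gamma$, exactly one of $[u,\pm w]_E$ jumps. Thus
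$$A([u,w]_E)+A([u,-w]_E)=2A(u;M\setminus E)+2A(w;E)+\mathcal H^n(\Gamma).$$
On such data the right side is continuous, and both terms on the left are lower semicontinuous. Therefore
$$[u,w]_E\in\mathcal U\ \text{ depends continuously on such }(u,w,\psi,t).\tag{2}$$

**Lemma 2.** *For every $\delta>0$ there is $\eta>0$ with the following property. A continuous map from a sphere to $\mathcal C^{a+1}$ with $L^1$-diameter less than $\eta$ extends to a continuous map from the ball to $\mathcal C$ with $L^1$-diameter less than $\delta$. The extension increases $\max A$ by at most $\delta$.*

*Proof.* By $L^1$-compactness it suffices to treat maps into a small $L^1$-ball about a fixed $w\in\mathcal C$. Take a Morse function $f:M\to(0,1)$ and a $\psi$ given by Lemma 1 for $\{w\}$. Put
$$E_t=\psi(\{f<t\}),\qquad h_t=[1,w]_{E_t},\qquad l_t=[-1,w]_{E_t}.$$
By (2), the functions $h_t,l_t$ form a compact subset of $\mathcal C$. By lower semicontinuity there is $\eta<\delta/2$ such that $A(h')>A(h)-\delta/2$ whenever $h$ is near this subset and $\|h'-h\|_1<\eta$.

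Now take a map into $\{\|u-w\|_1<\eta\}$. Perturb $\psi$ slightly so that Lemma 1 holds for $w$ and for the image of the map. By (2),
$$[u,w]_{E_t}=(u\wedge h_t)\vee l_t,\qquad0\le t\le1,$$
contracts the map to $w$. It does not increase the $L^1$-distance to $w$. Both $\|u\vee h_t-h_t\|_1$ and $\|u\wedge l_t-l_t\|_1$ are less than $\eta$, so
$$A([u,w]_{E_t})\le A(u)+\big(A(h_t)-A(u\vee h_t)\big)+\big(A(l_t)-A(u\wedge l_t)\big)\le A(u)+\delta.\qquad∎$$

Let $\mathcal B^t_\eta=\{u\in\mathcal U:A(u)<t,\ m(u)<\eta\}$, with the $L^1$ topology.

**Lemma 3.** *For every $\delta\in(0,1)$ there is $\eta>0$ such that, for $s<t\le a$ and $q\le k$, a class in $H_q(\mathcal C^t,\mathcal C^s)$ that vanishes in $H_q(\mathcal B^t_\eta,\mathcal B^s_\eta)$ also vanishes in $H_q(\mathcal C^{t+\delta},\mathcal C^{s+\delta})$.*

*Proof.* The vanishing is witnessed by a map from a finite simplicial pair of dimension at most $k+1$ to $(\mathcal B^t_\eta,\mathcal B^s_\eta)$. On a subcomplex this map is the given cycle in $\mathcal C$, and we leave it unchanged there. Subdivide until every simplex has image of $L^1$-diameter less than $\eta$.

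At each remaining vertex, replace $u$ by $u'=\operatorname{sign}(u-\tau)$. By the coarea formula we can choose $|\tau|<1-\sqrt\eta$ with $A(u')\le A(u)/(1-\sqrt\eta)$. Since $|u'-u|\le2(1-|u|)/\sqrt\eta$, we have $\|u'-u\|_1\le2\sqrt\eta$.

Extend over the skeleta using Lemma 2. There are at most $k+1$ stages. So, for small $\eta$, the supremum of $A$ on each simplex increases by less than $\delta$. ∎

## 4. The deformation theorem

Put $d=2k+1$ and $L=d+3^d$.

An **$r$-family** is a continuous map $x\mapsto u_x\in\mathcal U$ on a finite complex $K$ of dimension at most $k$, together with finitely many disjoint compact *tubes* $T_\alpha\subset K\times M$. For each $x$ we require that:

- the slices $T_\alpha(x)\subset M$ have diameter less than $r$;
- at most $L$ of them are nonempty;
- $u_x$ is sharp outside their union.

Slices are upper semicontinuous in $x$, and small closed neighbourhoods of the tubes satisfy the same conditions. We always take $r$ so small that members of $2r$-families have $m(u_x)\le r$.

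For a vector field put $\operatorname{dil}X=\max_{|e|=1}\langle\nabla_eX,e\rangle\ge0$. Its time-$\tau$ flow stretches distances by at most $\exp(\tau\operatorname{dil}X)$. The next lemma repairs stretched slices cheaply.

**Lemma 4.** *There are $C_0,r_0>0$ and $\ell_0\in(0,\log2)$ such that the following holds for $r<r_0$. Consider a $2r$-family with areas at most $a+1$. Suppose its slices over $x$ have diameter less than $e^{\ell(x)}r$, where $\ell:K\to[0,\ell_0]$ is continuous. Then there are vector fields $Y_x$, continuous in $x$ and with $\|Y_x\|_{C^1}\le C_0$, whose flows for time $\ell(x)$ turn it into an $r$-family. Along the flow, area increases by at most $C_0r^2\ell(x)$.*

*Proof.* Given at most $L$ points, we first construct a field $Y$ with
$$|Y|\le Cr,\qquad|\nabla Y|\le C,\qquad\operatorname{div}_\Pi Y\le Cr^2\ \text{ for all hyperplanes }\Pi,\tag{3}$$
and with $\langle\nabla_eY,e\rangle\le-1$ for unit vectors $e$ within distance $5r$ of the points.

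Embed $M$ isometrically in Euclidean space. Start with the given points as centres and $R=10r$. Whenever two centres are closer than $10LR$, discard one and multiply $R$ by $21L$. At the end $R\le Cr$, the centres are $10LR$-separated, and the Euclidean balls of radius $R/2$ about them cover the required region.

For a centre $p$ put
$$f_p(y)=\tfrac12R^2\log(R^2+|y-p|^2),\qquad\omega=\frac{R^2}{R^2+|y-p|^2}.$$
Then $|\nabla f_p|\le R/2$. The component of $y-p$ normal to $M$ is $O(|y-p|^2)$, so on $M$
$$\nabla^2f_p(e,e)=\omega\Big(1-\frac{2\langle y-p,e\rangle^2}{R^2+|y-p|^2}\Big)+O(R^2).$$
Since $n\ge2$, the main term has nonnegative trace on every hyperplane. It is at least $12/25$ when $|y-p|\le R/2$, and there the other centres contribute at least $-1/81$ in total. So $Y=-4\sum_p\nabla f_p$ works.

Near each $x_0\in K$, use this field for one point from each nonempty slice over $x_0$. Patch by a partition of unity on $K$. The resulting $Y_x$ satisfies (3), and it contracts at rate at least $1$ within distance $3r$ of the slices over $x$.

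For small $\ell_0$, points move by at most $r$. Minimizing geodesics between points of a moving slice therefore stay in the contracting region, and its diameter shrinks at least by the factor $e^{-\ell(x)}$. The area bound follows from (3). ∎

Call $(u,V)\in\mathcal P$ **$r$-critical** if it has the following two properties.

**(i)** $\delta V(X)\ge-C_0r^2\operatorname{dil}X$ for every smooth vector field $X$.

**(ii)** There is a union $S$ of at most $2L$ closed balls of radius $2r$ outside which $u$ is sharp and $V=V_u$. The function $u$ minimizes $A$ under compactly supported changes in every ball of radius $r/2$ disjoint from $S$. Its boundary in $M\setminus S$, which is smooth and minimal by (F2), has index at most $k$.

**Proposition 5.** *Fix $r<r_0$ and $b\le a$. Let $\mathcal O\subset\mathcal P$ be an open set containing all $r$-critical pairs of mass $b$. Let $(u^j_x)$ be a sequence of $r$-families with $\max_xA(u^j_x)\to b$, and let $\varepsilon_j\downarrow0$.*

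*For large $j$, the $j$-th family is homotopic to an $r$-family in which every member has area less than $b$ or lies in $\mathcal O$. Along the homotopy $m\le r$, and the area of each member exceeds its initial value by at most $\varepsilon_j$.*

*Proof.* We omit the index $j$ and embed each $K$ in $\mathbb R^d$. Every modification below is joined to its input by a straight line or a flow, through $2r$-families.

**Step 1. Rounding reduces the number of slices from $L$ to $d$.**

Let the tubes be $T_1,\dots,T_N$. Choose open neighbourhoods $O_\alpha$ whose closures are still tubes.

Fix $\alpha$ and $x_0\in K$. By Lemma 1 there is a $C^1$ domain $Q$, possibly empty, with $T_\alpha(x_0)\subset Q\Subset O_\alpha(x_0)$ and with $\partial Q$ null for every $|Du_x|$. By the coarea formula, some $w_0=\operatorname{sign}(u_{x_0}-\tau)\in\mathcal C$ has $A(w_0;Q)\le A(u_{x_0};Q)$. It agrees with $u_{x_0}$ near $\partial Q$.

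Approximate $w_0$ by a smooth set and apply Lemma 1 again. This gives $w\in\mathcal C$, arbitrarily close to $w_0$, such that $|Dw|(\partial Q)=0$ and $|Dw|\perp|Du_x|$ for all $x$. By (2) we can arrange that, for all $x$ near $x_0$,
$$T_\alpha(x)\subset Q\Subset O_\alpha(x),\qquad A([u_x,w]_Q)<A(u_x)+\frac{\varepsilon_j}{2N}.\tag{4}$$

Give each $\alpha$ its own cubical grid in $\mathbb R^d$, with walls $\{x_i\in h(\mathbb Z+\alpha/N)\}$. For small $h$, each open cube of this grid can be assigned one pair $(Q_\alpha,w_\alpha)$ satisfying (4) throughout its intersection with $K$. Let $W_\alpha$ be the closed $h/(3N)$-neighbourhood of the walls. Choose a continuous $s_\alpha:K\to[0,1]$ that equals $0$ near the walls and $1$ off $W_\alpha$. Put
$$u'_x=u_x+\sum_\alpha s_\alpha(x)\,1_{Q_\alpha}(w_\alpha-u_x).$$
The sets $\overline Q_\alpha$ are disjoint and the measures involved are mutually singular, so
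$$A(u'_x)=A(u_x)+\sum_\alpha s_\alpha(x)\big(A([u_x,w_\alpha]_{Q_\alpha})-A(u_x)\big).$$
Thus $u'_x$ is continuous in $x$, and area has increased by at most $\varepsilon_j/2$.

The sets $\overline O_\alpha\cap(W_\alpha\times M)$ are tubes for $u'$. Each coordinate of $x$ is close to a wall of at most one grid. Hence at most $d$ slices over $x$ are nonempty.

**Step 2. Possible limits and ways to improve them.**

A *move* is a pair of smooth functions $\zeta:M\to[0,1]$ and $w:M\to[-1,1]$ with $\operatorname{diam}\operatorname{spt}\zeta<r$. Its *support* is $\operatorname{spt}\zeta$. Its *gain* is the continuous function on $\mathcal P$ given by
$$\operatorname{gain}(u,V)=\int\zeta\,d\|V\|-\frac12\int_M|\zeta\nabla w+(w-u)\nabla\zeta|.$$
If $u$ is sharp on the support, then $Du$ is singular on $\{\zeta>0\}$. Hence
$$A\big(u+s\zeta(w-u)\big)=A(u)-s\operatorname{gain}(u,V_u)\qquad(0\le s\le1).\tag{5}$$
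Call moves *separated* if their supports are pairwise more than $r$ apart. Call a pair *improvable* if it has $L$ separated moves of positive gain.

To record the position of the slices, let $\mathcal M$ be the compact space of nonnegative measures on $M$ of mass at most $L$. Put
$$S(\mu)=\{y:\mu(\overline B_r(y))\ge1\}.$$
This compact set is upper semicontinuous in $\mu$ and is covered by $L$ closed balls of radius $2r$. Call $(u,V,\mu)$ *unstable* if the second variation of $V$ is negative definite on a $(k+1)$-dimensional space of fields supported in $M\setminus S(\mu)$. Improvability and instability are open conditions.

Let $\mathcal Q$ be the compact set of triples $(u,V,\mu)\in(\mathcal P\setminus\mathcal O)\times\mathcal M$ such that $\mathbf M(V)=b$, property (i) holds, and $u$ is sharp off $S(\mu)$. We claim that *every triple in $\mathcal Q$ is improvable or unstable.*

Suppose a triple is neither. Take a maximal separated collection of moves of positive gain. The support of every move of positive gain then meets one of fewer than $L$ closed balls of radius $2r$. Let $S$ be the union of these balls and those covering $S(\mu)$.

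Let $B$ be a ball of radius at most $r/2$ disjoint from $S$, and let $u'\in\mathcal U$. Take $\zeta\in C_c^\infty(B;[0,1])$ equal to $1$ near $\operatorname{spt}(u'-u)$. Letting smooth functions $w$ converge strictly to $u'$ gives
$$\int\zeta\,d\|V\|\le\frac12\int\zeta\,d|Du'|.$$
With $u'=u$ this shows that $V=V_u$ off $S$. For general $u'$ it then shows that $u$ minimizes in $B$. The index bound holds because the triple is not unstable. So $(u,V)$ is $r$-critical of mass $b$ and lies outside $\mathcal O$. This contradiction proves the claim.

Define the *top set* of our sequence of families to be the compact set of subsequential limits of members whose areas tend to $b$. Each remaining modification has a size $\chi(x)\ge0$ with two properties, uniformly in $j$:

- area drops by at least a positive constant times $\chi^2$, up to an error $o(1)$;
- the displacement in $\mathcal P$ tends to $0$ with $\chi$.

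Since $\limsup_j\max A\le b$, these properties imply:

$(*)$ *Every point of the new top set is a limit of old members with $A\to b$ and $\chi\to0$.*

**Step 3. Local moves.**

The triples of $\mathcal Q$ that are not unstable form a compact set, and all of them are improvable. Choose a compact neighbourhood $\mathcal N\subset\mathcal P$ of their pairs, a finite list of moves, and $\gamma>0$, such that every pair in $\mathcal N$ has $L$ separated moves from the list with gain greater than $\gamma$.

Take a fine grid in $\mathbb R^d$. Consider its closed cubes $I$ that contain some $x$ with $u_x\in\mathcal N$, and let $I'$ be the concentric closed cube $3/2$ times as large. If the grid is fine enough, then for each $I$:

- some $L$ separated moves from the list have gain greater than $\gamma$ throughout $I'\cap K$;
- all slices over $I'\cap K$ together are covered by $d$ sets of diameter less than $r$.

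Choose one of these moves $(\zeta_I,w_I)$ for each $I$ in turn. Its support must avoid those $d$ sets and the supports already chosen for the at most $3^d-1$ neighbouring cubes. Each of these sets excludes at most one of the $L$ moves, so a choice exists.

Let $s_I:K\to[0,1]$ be continuous, equal to $1$ on $I$ and supported in $I'$. Put
$$u'_x=u_x+\sum_Is_I(x)\,\zeta_I(w_I-u_x).$$
Add the tubes $(I'\cap K)\times\operatorname{spt}\zeta_I$. All tubes are disjoint, and at most $d+3^d=L$ slices over any point are nonempty. By (5), $u'$ is continuous, so it is an $r$-family. Also by (5), area drops by at least $\gamma\chi$, where $\chi=\sum s_I\le3^d$. By $(*)$, the new top set misses the interior of $\mathcal N$.

**Step 4. Removing large index.**

There is a continuous map $x\mapsto\mu_x\in\mathcal M$ such that the slices over $x$ lie in $S(\mu_x)$. Indeed, near $x_0$ use a unit atom in each nonempty slice over $x_0$, and patch by a partition of unity. In this step we take the top set in $\mathcal P\times\mathcal M$. By Step 3, its intersection with $\mathcal Q$ consists of unstable triples.

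Cover this intersection by finitely many sets $\{\chi_l>0\}$, with $\chi_l:\mathcal P\times\mathcal M\to[0,1]$ continuous. Choose them so that on $\operatorname{spt}\chi_l$ inequality (1) holds for $k+1$ fixed fields supported off $S(\mu)$.

Treat the indices $l$ one at a time. Since $\dim K\le k$, the map $x\mapsto G(V_{u_x})\in\mathbb R^{k+1}$ can be approximated arbitrarily well by a nowhere vanishing map $\widetilde G$. Replace $u_x$ by $F_{v(x)}u_x$, where
$$v(x)=-\chi_l(u_x,V_{u_x},\mu_x)\,\frac{\widetilde G(x)}{|\widetilde G(x)|}.$$
The tubes and $\mu_x$ are unchanged. By (1), area drops by at least $\kappa\chi_l^2$ up to an arbitrarily small error. We make these errors add up to less than $\varepsilon_j/2$.

By $(*)$, the top set now misses $\mathcal Q$. Each of its triples has mass $b$ and is sharp off $S(\mu)$. So every top pair outside $\mathcal O$ violates (i).

**Step 5. Pull-tight.**

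Cover these pairs by finitely many sets $\{\chi_l>0\}$, with $\chi_l\ge0$ continuous on $\mathcal P$ and $\chi=\sum\chi_l\le1$. Choose them, together with fields $X_l$, so that
$$\delta V(X_l)+C_0r^2\operatorname{dil}X_l\le-1\quad\text{on }\operatorname{spt}\chi_l.$$
Flow $u_x$ along $X_x=\sum\chi_l(u_x)X_l$ for a small time $\tau$, independent of $j$. Then apply Lemma 4 with $\ell(x)=\tau\operatorname{dil}X_x$.

Since $\operatorname{dil}$ is sublinear, the change in area is at most $-\tau\chi+C\tau^2\chi^2\le-\tau\chi/2$, and area never exceeds its value at the start of this step. By $(*)$, the top set now lies in $\mathcal O$. Hence, for large $j$, every member of area at least $b$ lies in $\mathcal O$. ∎

## 5. Regularity and multiplicity one

**Proposition 6.** *Let $r_j\to0$, and let $(u_j,V_j)$ be $r_j$-critical pairs converging to $(u,V)$. Then $u$ is a critical set and $V=V_u$.*

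*Proof.* **The limit is smooth.** This part follows [Sh]. By (i), applied to $\pm X$, the varifold $V$ is stationary. In particular it has no atoms.

After passing to a subsequence, the sets $S_j$ in (ii) shrink to a finite set $P$. Let $\Sigma_j$ be the boundary of $u_j$ in $M\setminus S_j$. It is stable in at least one of any $k+1$ disjoint open sets. After adding at most $k$ points to $P$ and taking a diagonal subsequence, every point of $M\setminus P$ has a ball in which $\Sigma_j$ is eventually stable. By (F3), $\Sigma_j$ converges locally smoothly off $P$, with multiplicity, to $\Sigma=\operatorname{spt}\|V\|$.

Second variation is continuous under varifold convergence, so $\Sigma\setminus P$ has index at most $k$. It is therefore stable in small punctured balls about the points of $P$, since otherwise it would be unstable in infinitely many disjoint annuli. By (F3), $\Sigma$ is smooth and closed. Points have zero capacity because $n\ge2$, so $\Sigma$ has index at most $k$.

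It remains to rule out two or more sheets over a component $\Gamma$ of $\Sigma$. Once this is done, $u$ has boundary $\Sigma$ and $V=V_u$. So suppose there are at least two sheets.

**$\Gamma$ is strictly stable.** Let $\widetilde\Gamma$ be $\Gamma$ if $\Gamma$ is two-sided, and its two-sided double cover otherwise. Away from $P$, the sheets are disjoint minimal graphs over $\widetilde\Gamma$. By Harnack's inequality, the normalized difference of two of them subconverges to a positive Jacobi field on $\widetilde\Gamma$ minus finitely many points. Hence $\widetilde\Gamma$ is stable, again because points have zero capacity.

Since $g$ is bumpy, the first eigenvalue $\lambda_1$ of $\widetilde\Gamma$ is positive. The first eigenfunction $\phi>0$ descends to $\Gamma$, and
$$\Delta_\Gamma\phi+J\phi=-\lambda_1\phi,\qquad J=|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu).$$

**The sheets stay apart.** Fix a small closed disc in $\Gamma\setminus P$ and two consecutive sheets near it. Their gap over the disc is at least a constant times $r_j$.

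Otherwise, along a subsequence, the gap is $o(r_j)$ at some point. By Harnack's inequality it is $o(r_j)$ on the disc of radius $r_j/4$ about that point. Reverse the sign of $u_j$ between the sheets over this small disc. This removes area of order $r_j^n$ and adds only $o(r_j^n)$, contradicting (ii).

Let $z$ be the locally defined signed distance to $\Gamma$. We have found $\beta>0$ such that every tubular neighbourhood $U$ of $\Gamma$ satisfies
$$\int_Uz^2\,d\|V_j\|\ge\beta r_j^2\qquad\text{for large }j.\tag{6}$$

**Squeezing.** Extend $\varphi=\log\phi$ to be constant along normal geodesics, and put
$$W=z\nabla z-z^2\nabla\varphi.$$
This field is well defined near $\Gamma$ even if $\Gamma$ is one-sided. For a hyperplane $\Pi$ let $\vartheta=|\nabla^\Pi z|$. The identities $\Delta z=-Jz+O(z^2)$ and $\nabla^2z(\nabla z,\cdot)=0$, together with the equation for $\phi$, give
$$\begin{aligned}\operatorname{div}_\Pi\nabla z&=-Jz+O(z^2+\vartheta^2),\\ \operatorname{div}_\Pi\nabla\varphi&=-J-\lambda_1-|\nabla\varphi|^2+O(|z|+\vartheta).\end{aligned}$$
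Hence there is $\beta'>0$ such that, for small $|z|$ and all $\Pi$,
$$\operatorname{div}_\Pi W=|\nabla^\Pi z-z\nabla\varphi|^2+\lambda_1z^2+O\big(|z|(z^2+\vartheta^2)\big)\ge\beta'z^2.\tag{7}$$

Let $\varepsilon$ be so small that $\{|z|\le\varepsilon\}$ meets $\Sigma\cup P$ only in $\Gamma$. Take a logarithmic cutoff $\chi(|z|)\in[0,1]$ that equals $1$ near $0$, vanishes for $|z|\ge\varepsilon$, and satisfies $|z\chi'|\le\varepsilon$. Since $\langle\nabla_eW,e\rangle\ge-C|z|$ and $|W|\le C|z|$, we have $\operatorname{dil}(-\chi W)\le C\varepsilon$.

For large $j$, $V_j$ has no mass where $0<\chi<1$. So (6), (7) and (i) give
$$\beta\beta'r_j^2\le\delta V_j(\chi W)\le C_0C\,\varepsilon\,r_j^2.$$
The constants do not depend on $\varepsilon$, so this is a contradiction. ∎

## 6. Near a critical set

Let $u_0$ be a critical set with boundary $\Sigma$, area $c<a$ and index $i$. Let $\nu$ be the outer normal. Let $\phi_1,\dots,\phi_i$ be orthonormal eigenfunctions for the negative eigenvalues of the second variation $\mathcal I$. Extend each $\phi_l$ to a smooth function on $M$, and extend $\phi_l\nu$ to a vector field $X_l$. Put
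$$\pi(u)=\Big(\tfrac12\int_M(u-u_0)\phi_l\Big)_{l=1}^i\in\mathbb R^i.$$

**Lemma 7.** *There is $\rho_0>0$ such that $A(u)>c$ whenever $u\in\mathcal C$, $\pi(u)=0$ and $0<\|u-u_0\|_1\le\rho_0$.*

*Proof.* Put $A^*=A+\Lambda|\pi|^2$. On the set bounded by a $C^1$-small normal graph $f$,
$$A^*=c+\tfrac12\mathcal I(f)+\Lambda\sum_l\Big(\int_\Sigma f\phi_l\Big)^2+o(\|f\|_{H^1}^2).$$
By nondegeneracy we can fix $\Lambda$ so that this exceeds $c$ for all small $f\ne0$.

Suppose that $u_j\in\mathcal C$ satisfy $A^*(u_j)\le c$ and $0<\delta_j=\|u_j-u_0\|_1\to0$. The divergence theorem, applied to an extension of $\nu$ of length at most $1$, gives $A(w)\ge c-C\|w-u_0\|_1$ for some $C>0$. Let $w_j$ minimize
$$A^*(w)+2C\,\big|\,\|w-u_0\|_1-\delta_j\big|$$
over $\mathcal C$. The minimum is at most $c$. Hence $A^*(w_j)\le c$ and $\frac23\delta_j\le\|w_j-u_0\|_1\le2\delta_j$.

The terms added to $A$ are uniformly Lipschitz in $L^1$. By (F2), $w_j$ is bounded by a nonzero $C^1$-small graph. This is a contradiction. ∎

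The map $v\mapsto\pi(F_vu_0)$ has invertible derivative at $0$. Multiply the $X_l$ by a small constant so that, on the closed unit ball $D^i$:

- this map is an embedding, and $\|F_vu_0-u_0\|_1<\rho_0/2$;
- $\operatorname{dil}(\sum v_lX_l)\le\ell_0|v|$;
- inequality (1) holds near $V_{u_0}$.

We call $v\mapsto F_vu_0$ the *disc* of $u_0$. It satisfies $A(F_vu_0)\le c-\kappa|v|^2$. We use the same fields for $u_0$ and $-u_0$.

**Lemma 8.** *For small $\rho>0$, inequality (1) holds for all pairs with $\|u-u_0\|_1\le2\rho$ and $\mathbf M(V)\le c+\rho$. Moreover there is $\theta\in(0,\rho)$ such that, for $u\in\mathcal U$,*
$$\rho\le\|u-u_0\|_1\le2\rho,\quad A(u)\le c+\theta,\quad m(u)\le\theta\quad\Longrightarrow\quad|G(V_u)|\ge\theta.$$
*If $i=0$, this means that there is no such $u$.*

*Proof.* By (F1), the pairs in the first statement converge to $(u_0,V_{u_0})$ as $\rho\to0$. This proves the first statement.

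If the second fails, a limit gives a pair with $u\in\mathcal C$, $\rho\le\|u-u_0\|_1\le2\rho$, $\mathbf M(V)\le c$ and $G(V)=0$. For small $\rho$, the map $v\mapsto\pi(F_vu)$ is uniformly close to the embedding above. By degree theory it vanishes at some $v\in D^i$. Then Lemma 7 and (1) give
$$c\le A(F_vu)\le\mathbf M(F_{v\#}V)\le c-\kappa|v|^2.$$
Thus $v=0$, and Lemma 7 forces $u=u_0$, a contradiction. ∎

## 7. Proof of the theorem

By (F4), there are finitely many critical sets of area at most $a$.

**Proposition 9.** *Let $q\le k$ and $s<t<a$.*

*(a) If $[s,t]$ contains no critical value, then $H_q(\mathcal C^t,\mathcal C^s)=0$.*

*(b) Let $c$ be a critical value, and let $s=c-\varepsilon$ and $t=c+\varepsilon$ with $\varepsilon$ small. Then the discs of the critical sets of area $c$ and index $q$ form a basis of $H_q(\mathcal C^t,\mathcal C^s)$.*

*Proof.* In (b), use a common $\kappa$ for all critical sets $u_0$ of area $c$. Take $\varepsilon<\kappa/2$ so small that $c$ is the only critical value in $[s,t]$. By Lemma 7, compactness and lower semicontinuity, we may also assume that no $u\in\mathcal C^t$ has $\pi(u)=0$ and $\|u-u_0\|_1=\rho_0$.

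**Independence.** Put $U=\{u\in\mathcal C^t:\|u-u_0\|_1<\rho_0\}$ and $\mathcal S=U\cap\pi^{-1}(0)$. Then $\mathcal S$ is closed in $\mathcal C^t$. By Lemma 7 it misses $\mathcal C^s$ and all the other discs. So the map
$$H_q(\mathcal C^t,\mathcal C^s)\to H_q(\mathcal C^t,\mathcal C^t\setminus\mathcal S)\cong H_q(U,U\setminus\mathcal S)\xrightarrow{\pi_*}H_q(\mathbb R^q,\mathbb R^q\setminus0),$$
defined for $u_0$ of index $q$, sends the disc of $u_0$ to the generator and the other discs to zero.

**Spanning.** We treat (a) and (b) together; in (a) there are no discs. Let $\sigma$ be a class. For small $\delta>0$, both $\sigma$ and the discs come from $(\mathcal C^{t'},\mathcal C^{s'})$, where $t'=t-\delta$ and $s'=s-\delta$. We may assume that $[s',t']$ contains the same critical values as $[s,t]$.

Take $\eta$ from Lemma 3, and let $\mathcal D\subset H_q(\mathcal B^{t'}_\eta,\mathcal B^{s'}_\eta)$ be the span of the discs. By Lemma 3 it suffices to show that the image of $\sigma$ lies in $\mathcal D$. Suppose it does not.

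In (a) put $\mathcal O=\emptyset$. In (b) choose $\rho<\varepsilon-\delta$ so small that Lemma 8 applies to each $u_0$ and the closed $L^1$-balls of radius $2\rho$ about the $u_0$ are disjoint. We also require that $A(u)>s'$ and $m(F_vu)<\eta$ on these balls, for $|v|\le1$. Take $\theta$ from Lemma 8 and put
$$\mathcal O=\{(u,V):\mathbf M(V)<c+\theta,\ \|u-u_0\|_1<\rho\text{ for some }u_0\}.$$

By Proposition 6, we can fix $r<\min(r_0,\eta)$ such that all $r$-critical pairs with mass in $[s',t']$ lie in $\mathcal O$. In (b) we also require $r\le\theta$ and $C_0\ell_0r^2\le\theta$.

Call an $r$-family $(K,K_0)\to(\mathcal B^{t'}_\eta,\mathcal B^{s'}_\eta)$ *essential* if the image of $H_q(K,K_0)$ is not contained in $\mathcal D$. A representative of $\sigma$, with no tubes, is essential. Put
$$b=\inf\{\max_xA(u_x):(u_x)\text{ is essential}\}\in[s',t').$$

Apply Proposition 5 to a minimizing sequence, with $\varepsilon_j$ so small that the homotopies are maps of pairs. We obtain an essential family in which every member has area less than $b$ or lies in $\mathcal O$. Its largest area is at least $b$, so it is attained in $\mathcal O$. In (a) this is a contradiction. In (b) it shows that all areas are less than $c+\theta$.

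We now cut out the part of the family near the $u_0$. Subdivide $K$ finely. Let $K_1$ be the union of the closed simplices that contain some $x$ with $\|u_x-u_0\|_1\le\rho$ for some $u_0$. Let $K_2$ be the union of the other closed simplices, and put $E=K_1\cap K_2$. Then:

- on $K_1$ we have $\|u_x-u_0\|_1\le2\rho$ for a locally constant $u_0$, so $K_1\cap K_0=\emptyset$;
- on $K_2$ we have $A(u_x)<b$;
- $\dim E\le k-1$, and $|G(V_{u_x})|\ge\theta$ on $E$ by Lemma 8.

Attach a collar $E\times[0,1]$ to $K$ along $E\times\{0\}$. On the collar take the functions $F_{\tau v(x)}u_x$, where $v(x)=-G(V_{u_x})/|G(V_{u_x})|$, and transport the tubes with them. Apply Lemma 4 with $\ell=\ell_0\tau$ on the collar and $\ell=0$ on $K$. The result is an $r$-family. By (1), its area at $(x,\tau)$ is at most
$$A(u_x)-\theta\tau-\kappa\tau^2+C_0\ell_0r^2\tau\le A(u_x)-\kappa\tau^2.\tag{8}$$
At $\tau=1$ this is less than $c+\theta-\kappa<s'$.

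Split any relative cycle of $(K,K_0)$ along $E$, and add the prism over the cut to both parts. This writes it as a sum of relative cycles of the two pairs
$$\big(K_1\cup E\times[0,1],\ E\times\{1\}\big),\qquad\big(K_2\cup E\times[0,1],\ K_0\cup E\times\{1\}\big).$$

On the first pair, undo the flow of Lemma 4, and then replace $u_x$ by $(1-\lambda)u_x+\lambda u_0$ for $0\le\lambda\le1$. By (8), the convexity of $A$ and the choice of $\rho$, this is a homotopy of maps into $(\mathcal B^{t'}_\eta,\mathcal B^{s'}_\eta)$. It ends at a map that factors through the discs. So the first pair contributes only classes in $\mathcal D$.

The family on the second pair is therefore essential. But by (8) all its areas are less than $b$. This contradicts the definition of $b$. ∎

**Passing to cycles.** In either case of Proposition 9, the discs define a map
$$\bigsqcup(D^i,\partial D^i)\to(\mathcal C^t,\mathcal C^s)$$
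that is equivariant for $u\mapsto-u$. It is an isomorphism on $H_q$ for $q\le k$.

Its algebraic mapping cone is a nonnegatively graded complex of free $\mathbb Z_2[\{\pm1\}]$-modules, exact in degrees at most $k$. The cone is therefore split exact in those degrees, and stays exact there after dividing by the group. Hence, for $q<k$, the dimension of $H_q(\mathcal Z^t,\mathcal Z^s)$ equals the number of minimal boundaries of index $q$ with area in $[s,t)$.

If $[s,a)$ contains no critical value, then $H_q(\mathcal Z^a,\mathcal Z^s)=0$ for $q<k$ as well, because every compact subset of $\mathcal Z^a$ lies in some $\mathcal Z^t$ with $t<a$.

**Conclusion.** We can thus choose $-1=t_0<\dots<t_N=a$ such that
$$\sum_{l=1}^N\dim H_q(\mathcal Z^{t_l},\mathcal Z^{t_{l-1}})=c_q(a)<\infty\qquad(q<k).$$
By the exact sequence of a triple, both $\dim H_p$ and $\sum_{q\le p}(-1)^{p-q}\dim H_q$ are subadditive along this filtration. Since $\mathcal Z^{-1}=\emptyset$, the theorem follows for $p<k$. As $k$ was arbitrary, it holds for all $p$. ∎
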